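\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ee}{\mathrm e}
\newcommand{\dV}{\,\mathrm dV}
\newcommand{\ds}{\,\mathrm ds}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}

\title{{\sc Hyperbolic barriers for Ricci flows\\ in all dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that balls in an arbitrary complete Ricci flow have at most a
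dimensional constant times the volume of balls in the hyperbolic Ricci
flow, with no assumption on the curvature or the initial data.
We deduce a sharp Schwarz lemma for Ricci flow in all dimensions, a sharp
decay estimate for the volume entropy, and Schoen's hyperbolic volume
conjecture for every metric whose Ricci flow exists for all time.
\end{abstract}

\section{Introduction}

A Ricci flow, in the sense of Hamilton \cite{Ham82}, is a smooth family of
metrics $g(t)$ on a connected manifold $\M^n$ that solves
\begin{equation}
  \frac{\partial}{\partial t}g(t)=-2\Ric[g(t)].
\end{equation}
It is called \textbf{instantaneously complete} if $g(t)$ is complete
whenever $t>0$. On surfaces, such flows are governed by the hyperbolic
metric in the following way.

\begin{thm}{\rm (Giesen-Topping \cite{GT11}, Topping \cite{Top15}.)}
  Let $(\M^2,H)$ be a complete hyperbolic surface. Every smooth metric
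  conformal to $H$ is the initial metric of a unique instantaneously
  complete Ricci flow $g(t)$, $t\in[0,\infty)$. This flow satisfies
  \begin{equation}\label{eq:2d}
    (2t)H\le g(t),
  \end{equation}
  and $\frac1{2t}g(t)\to H$ smoothly locally as $t\to\infty$.
\end{thm}

The barrier \eqref{eq:2d} is behind both the completeness and the
convergence. It is obtained in \cite[Lemma 2.1]{GT11} by feeding Chen's
bound $K\ge-\frac1{2t}$ into Yau's Schwarz lemma. That argument breaks down
in higher dimensions. There is no preserved conformal class, and Chen's
bound controls only the scalar curvature. The Ricci curvature can tend to
$-\infty$ at a positive time \cite{Max14}, and a bound on the scalar
curvature cannot take its place in Bishop's volume comparison \cite{KSX23}.

In this paper we show that the barrier nevertheless survives in every
dimension. The model is the Ricci flow $2(n-1)t\,H$ on hyperbolic space
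$(\Hy^n,H)$, where hyperbolic always means of sectional curvature $-1$.
We write $\mathcal V_t(r)$ for the volume of a ball of radius $r$ in this
flow at time $t$.

\begin{thm}{\rm (Main theorem.)}\label{thm:main}
  Let $\bigl(g(t)\bigr)_{t\in(0,T)}$ be a Ricci flow on $\M^n$, $n\ge2$,
  which is complete at each time and may have unbounded curvature.
  \begin{enumerate}
  \item[(i)] There exists $C=C(n)<\infty$ such that for all $x\in\M$, $r>0$
    and $t\in(0,T)$,
    \[ \vol_{g(t)}\B_{g(t)}(x;r)\le C\,\mathcal V_t(r). \]
    In particular, the exponential rate of volume growth of $g(t)$ is at
    most $\sqrt{\frac{n-1}{2t}}$.
  \item[(ii)] Suppose $n\ge3$, and let $f:\M\to\N$ be a continuous map to a
    complete hyperbolic manifold $(\N^n,H)$. Then for all $t\in(0,T)$ and
    $\varepsilon>0$, $f$ is homotopic to a locally Lipschitz map $F$ with
    \[ F^*\mathrm dV_{2(n-1)tH}\le(1+\varepsilon)\dV_{g(t)}
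       \qquad\text{almost everywhere.} \]
  \end{enumerate}
\end{thm}

Hyperbolic flows show that (i) is optimal up to the value of $C$, and that
the factor $2(n-1)t$ in (ii) cannot be increased. For $n=2$ and $F$ the
identity, the inequality in (ii) with $\varepsilon=0$ is exactly
\eqref{eq:2d}.

For a closed manifold, the \emph{volume entropy} $h[g]$ is the exponential
growth rate of the volume of balls in the universal cover. Here we can also
take the initial metric into account.

\begin{thm}\label{thm:entropy}
  Let $\bigl(g(t)\bigr)_{t\in[0,T)}$ be a Ricci flow on a closed manifold
  $\M^n$, $n\ge2$, and put $h(t):=h[g(t)]$. Then
  \[ h(t)^2\le\frac{h(0)^2}{1+\frac{2t}{n-1}\,h(0)^2}
     \qquad\text{for all }t\in[0,T). \]
\end{thm}

Equality holds if $g(0)$ is hyperbolic. The significance of having the
exact constant in these results comes from the following problem.

\begin{conj}(Schoen \cite{Sch89}.)\label{conj}
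  If $(\M^n,H)$ is a closed hyperbolic manifold and $g_0$ is a metric on
  $\M$ with $R[g_0]\ge-n(n-1)$, then $\vol_{g_0}\M\ge\vol_H\M$.
\end{conj}

This is known for $n=2$ by Gauss-Bonnet and for $n=3$ by the work of
Perelman (see \cite{AST07}). To our knowledge it is open for $n\ge4$. We
prove that it can only fail through a finite-time singularity of the Ricci
flow, and that the singularity would have to occur before an explicit time.

\begin{thm}\label{thm:schoen}
  Let $\bigl(g(t)\bigr)_{t\in[0,T)}$ be a Ricci flow on a closed oriented
  manifold $\M^n$, $n\ge3$, with $R[g(0)]\ge-n(n-1)$. Let $f:\M\to\N$ be a
  map of nonzero degree to a closed oriented hyperbolic manifold
  $(\N^n,H)$. Then
  \begin{equation}\label{eq:schoen}
    \vol_{g(0)}\M\ge
    \left(\frac{2(n-1)t}{1+2(n-1)t}\right)^{\frac n2}|\deg f|\,\vol_H\N
    \qquad\text{for all }t\in(0,T).
  \end{equation}
  If $T=\infty$, then $\vol_{g(0)}\M\ge|\deg f|\vol_H\N$, with equality only
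  if $g(0)$ is hyperbolic and $f$ is homotopic to a Riemannian covering.

  Moreover, whether or not such a map exists, if $T=\infty$ then the
  simplicial volume satisfies $\|\M\|\le c(n)\vol_{g(0)}\M$.
\end{thm}

The last inequality is the one conjectured by Gromov for all metrics with
this scalar curvature bound. Finally, we obtain a higher-dimensional form of
the uniformising effect observed in \cite{GT11}.

\begin{thm}\label{thm:conv}
  Let $(\M^n,H)$ be a closed oriented hyperbolic manifold, $n\ge3$, let
  $\bigl(g(t)\bigr)_{t\in[0,\infty)}$ be any Ricci flow on $\M$, and put
  $\hat g(t):=\frac1{2(n-1)t}g(t)$. Then $\vol_{\hat g(t)}\M$ decreases to a
  limit $V_\infty\ge\vol_H\M$.

  If $V_\infty=\vol_H\M$, then for every sequence $t_i\to\infty$ there are
  smooth subsets $Z_i\subset\M$, whose volume and boundary area with respect
  to $\hat g(t_i)$ tend to zero, such that
  \[ \bigl(\M\setminus Z_i,\hat g(t_i)\bigr)\longrightarrow(\M,H) \]
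  in the measured Gromov-Hausdorff sense. This is always the case if $n=4$
  and $R[g(t)]\le C/t$ for some $C<\infty$ and all $t\geq 1$.
\end{thm}

We stress that we do not prove Conjecture \ref{conj} in full, since we have
no means of continuing the flow through singularities. Nor do we claim
smooth convergence in Theorem \ref{thm:conv}.

These results relate to earlier work as follows:
\begin{itemize}
\item Upper bounds for the volume of balls under Ricci flow were proved for
  closed manifolds by Zhang \cite{Zha12} and Bamler \cite{Bam20}. Bamler's
  estimate detects collapsing, which ours does not. For $r\gg\sqrt t$,
  however, it allows growth like $\ee^{Cr^2/t}$, and so gives no bound on
  the exponential rate. Exponential bounds in the special case of gradient
  expanding solitons are due to Munteanu-Wang \cite{MW14}.
\item Chen \cite{Che09} initiated the study of estimates that assume only
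  completeness. Huang-Peng \cite{HP26} have recently added Perelman's
  pseudolocality theorem to these. Pseudolocality needs almost Euclidean
  initial data, whereas Theorem \ref{thm:main} involves no initial data at
  all.
\item Manning \cite{Man04} showed that the volume entropy of a negatively
  curved surface decreases under the area-preserving Ricci flow. Theorem
  \ref{thm:entropy} concerns the unnormalised flow, in any dimension and
  with no condition on the curvature.
\item Besson-Courtois-Gallot proved Conjecture \ref{conj} for metrics close
  to $H$ \cite{BCG91}, and for metrics with $\Ric\ge-(n-1)$ \cite{BCG95}. We
  use their barycentre method to pass from (i) to (ii) in Theorem
  \ref{thm:main}. The convergence in Theorem \ref{thm:conv} comes from
  combining our entropy bound with a stability theorem of Song
  \cite{Son23}. Its four-dimensional part uses a Gauss-Bonnet argument in
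  the manner of Fang-Zhang-Zhang \cite{FZZ08}.
\end{itemize}

The article is organised as follows. After fixing a normalisation below, we
derive the apriori estimates in Section \ref{sect:est}. Perelman
\cite[Lemma 8.3]{Per02} and Bamler \cite{Bam20} bounded the heat operator
applied to the distance function from below, in one and in two variables
respectively. Our main observation is that the two-variable inequality has a
sharp form containing the logarithm of the Jacobian of the exponential map.
Thus points move apart quickly wherever there is excess volume, and after
integration this effect replaces a lower Ricci bound. The theorems are then
proved in Section \ref{sect:proofs}. The appendices contain a comparison
principle and the results that we quote.

\subsection*{Normalised Ricci flows}

We abbreviate $m:=n-1$. Given a Ricci flow $g(t)$ and $a\ge0$, define
\begin{equation}\label{eq:norm}
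  \hat g:=\frac{g(t)}{2m(t+a)},\qquad \tau:=\frac1{2m}\log(t+a).
\end{equation}
In the new time variable,
\begin{equation}\label{eq:nflow}
  \partial_\tau\hat g=-2\Ric[\hat g]-2m\hat g,\qquad
  \partial_\tau\mathrm dV=-\bigl(R[\hat g]+nm\bigr)\dV,
\end{equation}
so hyperbolic metrics are stationary. Suppose $g(t)$ is complete for all
$t>0$ and we choose $a=0$. Then the normalised flow exists back to
$\tau=-\infty$, and $R[\hat g]+nm\ge0$ by Theorem \ref{thm:chen}.

\section{Ricci flows compared with hyperbolic space}\label{sect:est}

Throughout this section, $\bigl(g(\tau)\bigr)_{\tau\in[\tau_0,\tau_1]}$ is a
smooth family of complete metrics on $\M^n$ such that, for some constant
$K\ge0$,
\begin{equation}\label{eq:super}
  \partial_\tau g\ge-2\Ric-2mg,\qquad \partial_\tau\mathrm dV\le K\dV.
\end{equation}
Let $d=d_\tau(x,y)$ be the distance function. A closed ball at time $\tau$ is
compact, so the metrics at nearby times are uniformly close to $g(\tau)$ on
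it. It follows that $d$ is locally Lipschitz on
$\M\times\M\times[\tau_0,\tau_1]$, and that each set
$\{(x,\tau):d_\tau(x_0,x)\le r\}$ is compact.

We call $(x,y,\tau)$ \emph{regular} if $y\ne x$ and $y$ is not in the cut
locus of $x$ at time $\tau$. The regular triples form an open set on which
$d$ is smooth, and for fixed $(x,\tau)$ almost every $y$ gives a regular
triple. In polar coordinates $(r,\theta)$ about $x$ we define
$\Theta=\Theta_\tau(x,y)>0$ on this set by
\begin{equation}\label{eq:theta}
  \mathrm dV(y)=\Theta\,\sinh^m r\;\mathrm dr\,\mathrm d\theta .
\end{equation}
Thus $\Theta\equiv1$ on $\Hy^n$. Finally, we write
\[ \Box:=\partial_\tau-\Delta_x-\Delta_y,\qquad z:=\log\cosh d\ge0. \]

\subsection{Bounds along a geodesic}

\begin{lemma}\label{lem:key}
  At every regular triple,
  \begin{equation}\label{eq:key}
    \Box d\ge 2\coth d\,\bigl(\log\Theta-m\bigr),
  \end{equation}
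  and consequently
  \begin{equation}\label{eq:keyz}
    \Box z\ge2\log\Theta-2n .
  \end{equation}
\end{lemma}

\begin{proof}
  Let $\gamma:[0,d]\to\M$ be the unit speed minimising geodesic from $x$ to
  $y$, and put $p(s):=-\Ric(\gamma',\gamma')-m$. By the first variation
  formula and \eqref{eq:super},
  \begin{equation}\label{eq:dt}
    \partial_\tau d\ge\int_0^dp\ds .
  \end{equation}
  Let $u(s)$ be the Laplacian of $d_\tau(x,\cdot)$ at $\gamma(s)$. It
  satisfies the Riccati inequality
  \[ u'+\frac{u^2}m\le-\Ric(\gamma',\gamma'). \]
  The function $w:=u-m\coth s$ is bounded near $s=0$ and equals
  $\frac{\mathrm d}{\mathrm ds}\log\Theta(x,\gamma(s))$. In terms of $w$ the
  inequality reads $w'+2w\coth s+w^2/m\le p$. Hence
  $(w\sinh^2s)'\le p\sinh^2s$, and
  \begin{equation}\label{eq:w}
    w(s)\le\frac1{\sinh^2s}\int_0^sp(\sigma)\sinh^2\sigma\,\mathrm d\sigma .
  \end{equation}
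  Taking $s=d$, and then repeating the argument with $\gamma$ reversed, gives
  \begin{equation}\label{eq:ends}
    \Delta_xd+\Delta_yd-2m\coth d\le
    \int_0^dp(s)\,\frac{\sinh^2s+\sinh^2(d-s)}{\sinh^2d}\ds .
  \end{equation}
  Alternatively we may integrate \eqref{eq:w} over $(0,d)$. Since
  $\Theta\to1$ as $s\to0$, this gives
  \begin{equation}\label{eq:jac}
    \log\Theta\le\int_0^dp(s)\sinh^2s\,\bigl(\coth s-\coth d\bigr)\ds
    =\int_0^dp(s)\,\frac{\sinh s\,\sinh(d-s)}{\sinh d}\ds .
  \end{equation}
  We know nothing about $p$, but the weights are related by the identity
  \[ \sinh^2s+\sinh^2(d-s)+2\cosh d\,\sinh s\,\sinh(d-s)=\sinh^2d, \]
  which follows from the addition formulae. Adding $2\coth d$ times
  \eqref{eq:jac} to \eqref{eq:ends} therefore yields
  \[ \Delta_xd+\Delta_yd+2\coth d\,\bigl(\log\Theta-m\bigr)\le\int_0^dp\ds, \]
  and \eqref{eq:key} follows from \eqref{eq:dt}. Finally, because
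  $|\nabla_xd|=|\nabla_yd|=1$,
  \[ \Box z=\tanh d\;\Box d-\frac2{\cosh^2d}\ge2\log\Theta-2m-2. \qedhere \]
\end{proof}

The next lemma is Perelman's distance estimate \cite[Lemma 8.3]{Per02} in the
form that we need. It will serve to localise the argument.

\begin{lemma}\label{lem:rho}
  Fix $x_0\in\M$ and put $r(x,\tau):=d_\tau(x_0,x)$. There exists
  $\Lambda\in(0,\infty)$ such that
  $\rho:=\ee^{\Lambda(\tau-\tau_0)}\sqrt{1+r^2}$ satisfies
  $(\partial_\tau-\Delta)\rho\ge0$ wherever $(x_0,x,\tau)$ is regular.
\end{lemma}

\begin{proof}
  The Ricci curvature is bounded on the compact set $\{r\le1\}$, and we let
  $C$ denote constants depending on this bound and on $n$. Where $r\le1$,
  Laplacian comparison and \eqref{eq:dt} give
  $(\partial_\tau-\Delta)r\ge-C/r$. Where $r\ge1$, we apply the second
  variation formula to parallel fields multiplied by $\phi(s)=\min\{s,1\}$
  and obtain
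  \[ \Delta r\le\int_0^r\bigl(m\phi'^2-\phi^2\Ric(\gamma',\gamma')\bigr)\ds
     \le C-\int_0^r\Ric(\gamma',\gamma')\ds . \]
  By \eqref{eq:dt}, $(\partial_\tau-\Delta)r\ge-C-mr$ there. In both cases
  $\zeta:=\sqrt{1+r^2}$ satisfies
  \[ (\partial_\tau-\Delta)\zeta
     =\frac r\zeta(\partial_\tau-\Delta)r-\zeta^{-3}\ge-\Lambda\zeta \]
  for a suitable $\Lambda$.
\end{proof}

\subsection{Integral bounds}

Let $\Phi(s):=\max\{s,0\}^3$, which is $C^2$, increasing and convex. For
$L\in\R$ define
\begin{equation}\label{eq:I}
  I(L,\tau):=\sup_{x\in\M}\int_\M
  \Phi\bigl(L-z(x,y,\tau)\bigr)\dV_{g(\tau)}(y)\in[0,\infty],
\end{equation}
and let $I_H(L)$ be the same quantity for $\Hy^n$. Both vanish for $L\le0$.

\begin{prop}\label{prop:main}
  With $S:=\tau_1-\tau_0$, we have for every $L\in\R$
  \[ I(L+2S,\tau_1)\le\ee^{KS}
     \Bigl[I(L,\tau_0)+\ee^n\bigl(I_H(L+2S)-I_H(L)\bigr)\Bigr]. \]
\end{prop}

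\begin{proof}
  We may assume that $I(L,\tau_0)<\infty$. Write $\sigma:=\tau-\tau_0$, take
  $\rho$ from Lemma \ref{lem:rho}, and for $\varepsilon>0$ define
  \[ u(x,y,\tau):=L+2\sigma-z(x,y,\tau)-\varepsilon\rho(x,\tau),
     \qquad \psi:=\Phi(u). \]
  Where $\psi\ne0$, both $d_\tau(x_0,x)$ and $d_\tau(x,y)$ are bounded. Thus
  $\psi$ is a Lipschitz function with compact support in
  $\M\times\M\times[\tau_0,\tau_1]$.

  Suppose that $(x_0,x,\tau)$ and $(x,y,\tau)$ are regular. By
  \eqref{eq:keyz}, Lemma \ref{lem:rho} and the convexity of $\Phi$,
  \[ \Box\psi=\Phi'(u)\,\Box u-\Phi''(u)\bigl(|\nabla_xu|^2+|\nabla_yu|^2\bigr)
     \le2\Phi'(u)\bigl(n+1-\log\Theta\bigr). \]
  We integrate this over the regular $y$, using \eqref{eq:theta}. Observe that
  \[ \Theta\,\bigl(n+1-\log\Theta\bigr)\le\ee^n\qquad\text{for all }\Theta>0, \]
  and that $0\le\Phi'(u)\le\Phi'(L+2\sigma-\log\cosh r)$. Therefore
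  \begin{equation}\label{eq:inty}
    \int_\M\Box\psi\dV(y)
    \le2\ee^n\int_{S^{n-1}}\!\int_0^\infty
    \Phi'(L+2\sigma-\log\cosh r)\sinh^mr\;\mathrm dr\,\mathrm d\theta
    =2\ee^nI_H'(L+2\sigma),
  \end{equation}
  where $\Box\psi$ denotes the pointwise value.

  Next we account for the cut locus. At each time, $z$ and $\rho$ are smooth
  increasing functions of squared distances, so they are locally semiconcave
  by Lemma \ref{lem:semi}(i). Hence $\psi$ is locally semiconvex on
  $\M\times\M$. By Lemma \ref{lem:semi}(ii), for every Lipschitz function
  $\eta=\eta(x)\ge0$ of compact support,
  \begin{equation}\label{eq:weak}
    \iint\langle\nabla\eta,\nabla_x\psi\rangle\dV(x)\dV(y)
    \le-\iint\eta\,(\Delta_x\psi+\Delta_y\psi)\dV(x)\dV(y).
  \end{equation}

  Now define
  \[ W(x,\tau):=\ee^{-K\sigma}\int_\M\psi(x,y,\tau)\dV_{g(\tau)}(y), \]
  which is Lipschitz and has compact support. The second inequality of
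  \eqref{eq:super} gives
  $\partial_\tau W\le\ee^{-K\sigma}\int\partial_\tau\psi\dV(y)$ almost
  everywhere. Combining this with \eqref{eq:weak} and \eqref{eq:inty}, we
  find that for almost every $\tau$
  \[ \int_\M\bigl(\eta\,\partial_\tau W+\langle\nabla\eta,\nabla W\rangle\bigr)\dV
     \le b'(\tau)\int_\M\eta\dV, \]
  where
  \[ b(\tau):=I(L,\tau_0)+\ee^n\bigl(I_H(L+2\sigma)-I_H(L)\bigr)\ge0 . \]
  Since $W(\cdot,\tau_0)\le b(\tau_0)$, Lemma \ref{lem:comp} implies that
  $W(\cdot,\tau_1)\le b(\tau_1)$. The proposition follows on letting
  $\varepsilon\searrow0$, by monotone convergence.
\end{proof}

To return to volumes of balls we use an elementary fact. Let $V_H(r)$ be the
volume of a ball of radius $r$ in $\Hy^n$.

\begin{lemma}\label{lem:balls}
  If $I(L,\tau)\le A\,I_H(L)$ for all $L>0$, then
  $\vol\B_{g(\tau)}(x;r)\le C(n)A\,V_H(r)$ for all $x\in\M$ and $r>0$.
\end{lemma}

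\begin{proof}
  Define $v$ by $v(\log\cosh r)=V_H(r)$. Up to factors depending only on $n$,
  $v(s)$ is comparable to $s^{n/2}$ for $s\le2$, and to $\ee^{ms}$ for
  $s\ge1$. Put $s:=\log\cosh r$ and $\delta:=\min\{s,1\}$. Then
  \[ I_H(s+\delta)=3\int_0^{s+\delta}(s+\delta-\sigma)^2\,v(\sigma)\,\mathrm d\sigma
     \le C(n)\,\delta^3v(s), \]
  while $\delta^3\vol\B_{g(\tau)}(x;r)\le I(s+\delta,\tau)$.
\end{proof}

\section{Volume growth and lower barriers}\label{sect:proofs}

\subsection{Volume of balls and entropy}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:main}(i)}]
  Normalise the flow as in \eqref{eq:norm} with $a=0$, and let $\tau_1$
  correspond to the given time $t$. Then \eqref{eq:super} holds with $K=0$ on
  $[\tau_1-S,\tau_1]$ for every $S>0$. Proposition \ref{prop:main} with $L=0$
  gives
  \[ I(2S,\tau_1)\le\ee^nI_H(2S)\qquad\text{for all }S>0. \]
  By Lemma \ref{lem:balls},
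  \begin{equation}\label{eq:bishop}
    \vol_{\hat g}\B_{\hat g}(x;r)\le C(n)\,V_H(r)
    \qquad\text{for all }x\in\M\text{ and }r>0.
  \end{equation}
  This is the claim, after scaling the metric by $2mt$.
\end{proof}

\begin{rmk}
  Testing the Rayleigh quotient with $\ee^{-s\,d(x,\cdot)/2}$ shows that the
  bottom of the spectrum of $-\Delta_{g(t)}$ is at most $\frac{n-1}{8t}$.
  Applying the theorem on the universal cover shows that if finitely many
  loops at $x$ generate a subgroup of $\pi_1(\M,x)$ with exponential growth
  rate $\omega$, then one of them has $g(t)$-length at least
  $\omega\sqrt{2t/(n-1)}$.
\end{rmk}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:entropy}}]
  Fix $t\in(0,T)$, and choose $a>0$ with $2a\,h(0)^2<m$. Normalise as in
  \eqref{eq:norm}, let $[\tau_0,\tau_1]$ correspond to $[0,t]$, and lift the
  flow to the universal cover. Since $\M$ is closed, \eqref{eq:super} holds
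  for some $K<\infty$.

  By the choice of $a$, the entropy of $\hat g(\tau_0)$ is
  $\sqrt{2ma}\,h(0)<m$. The deck group acts cocompactly, so there exists
  $A\ge\ee^n$ such that every ball of radius $r$ at time $\tau_0$ has volume
  at most $AV_H(r)$. The integrand in \eqref{eq:I} is a decreasing function
  of distance, and hence $I(L,\tau_0)\le A\,I_H(L)$ for all $L$. Proposition
  \ref{prop:main} now gives
  \[ I(L,\tau_1)\le\ee^{KS}A\,I_H(L)\qquad\text{for all }L. \]
  By Lemma \ref{lem:balls} the entropy of $\hat g(\tau_1)$ is at most $m$,
  which means that $2(t+a)h(t)^2\le m$. To finish, let $a$ increase to
  $\frac m{2h(0)^2}\in(0,\infty]$.
\end{proof}

\subsection{Maps to hyperbolic manifolds}

Once \eqref{eq:bishop} is available on the universal cover, we can use the
barycentre construction of \cite{BCG95}. We give the argument because our
manifolds need not be compact.

\begin{proof}[Proof of \textbf{Theorem \ref{thm:main}(ii)}]
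  Equip the universal cover $\tilde\M$ with the lift of
  $\hat g=\frac1{2mt}g(t)$. Let $\Gamma$ be the deck group, which acts
  isometrically on $\Hy^n$ through the homomorphism induced by $f$. Fix
  $p\in\tilde\M$, $o\in\Hy^n$ and $s>m$. Small balls about the points
  $\gamma p$ are disjoint and have equal volume. Thus \eqref{eq:bishop},
  applied to the lifted flow, shows that the functions
  $w_\gamma(x):=\ee^{-s\,d(x,\gamma p)}$ are locally uniformly summable over
  $\gamma\in\Gamma$.

  Let $\nu_\gamma$ be the visual probability measure on $\partial\Hy^n$ seen
  from $\gamma o$, and put $\mu_x:=\sum_\gamma w_\gamma(x)\nu_\gamma$. These
  finite measures have full support and no atoms. They are equivariant, and
  locally Lipschitz in $x$ with respect to total variation. The Busemann
  functions $B_\theta$ of $\Hy^n$, normalised to vanish at $o$, satisfy
  $\nabla^2B_\theta=H-\mathrm dB_\theta\otimes\mathrm dB_\theta$. Hence
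  $\int B_\theta\,\mathrm d\mu_x(\theta)$ is proper and has positive definite
  Hessian. Its minimum point $F(x)$ is characterised by
  \begin{equation}\label{eq:bar}
    \sum_{\gamma\in\Gamma}w_\gamma(x)\int\nabla B_\theta\bigl(F(x)\bigr)
    \,\mathrm d\nu_\gamma(\theta)=0 .
  \end{equation}
  The map $F$ is equivariant, and it is locally Lipschitz by the implicit
  function theorem. It descends to a map $\M\to\N$, which is homotopic to $f$
  along geodesics.

  At almost every $x$, the map $F$ and all the functions
  $d_\gamma:=d(\cdot,\gamma p)$ are differentiable, with
  $|\nabla d_\gamma|=1$. Let $\pi$ be the probability measure on
  $\Gamma\times\partial\Hy^n$ proportional to $w_\gamma(x)\nu_\gamma$, and
  define the symmetric endomorphisms
  \[ A:=\int\nabla B_\theta\otimes\nabla B_\theta\,\mathrm d\pi,\qquad
     A':=\int\nabla d_\gamma\otimes\nabla d_\gamma\,\mathrm d\pi \]
  of $T_{F(x)}\Hy^n$ and $T_x\tilde\M$ respectively. Both have trace one, and
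  $A$ is positive definite. Differentiating \eqref{eq:bar} in a direction $X$
  gives
  \[ (\mathrm{Id}-A)\,\mathrm dF(X)
     =s\int\langle\nabla d_\gamma,X\rangle\,\nabla B_\theta\,\mathrm d\pi . \]
  By the Cauchy-Schwarz inequality, the right-hand side has the form
  $sA^{1/2}QA'^{1/2}X$ for a linear map $Q$ of norm at most one. Using
  $\det A'\le n^{-n}$ and Theorem \ref{thm:bcg}(i), we obtain
  \[ |\Jac F|\le s^n\,\frac{(\det A)^{1/2}(\det A')^{1/2}}{\det(\mathrm{Id}-A)}
     \le\Bigl(\frac sm\Bigr)^n \]
  with respect to $\hat g$ and $H$. Choose $s$ so that
  $(s/m)^n=1+\varepsilon$, and scale both metrics by $2mt$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:schoen} and \ref{thm:conv}}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:schoen}}]
  Integrating the inequality of Theorem \ref{thm:main}(ii) and letting
  $\varepsilon\searrow0$ gives
  \begin{equation}\label{eq:vollower}
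    \vol_{g(t)}\M\ge(2mt)^{\frac n2}\,|\deg f|\,\vol_H\N .
  \end{equation}
  On the other hand $R[g(t)]\ge-\frac{nm}{1+2mt}$ by Theorem \ref{thm:chen},
  so
  \begin{equation}\label{eq:volupper}
    t\longmapsto(1+2mt)^{-\frac n2}\vol_{g(t)}\M
    \qquad\text{is weakly decreasing.}
  \end{equation}
  Together these prove \eqref{eq:schoen}. If $T=\infty$, we let $t\to\infty$
  to obtain $\vol_{g(0)}\M\ge|\deg f|\vol_H\N$.

  In the case of equality, the function in \eqref{eq:volupper} is constant,
  and so $R\equiv-\frac{nm}{1+2mt}$. The equation
  $\partial_tR=\Delta R+2|\Ric|^2$ then forces $\Ric[g(0)]=-m\,g(0)$. Bishop's
  theorem gives $h[g(0)]\le m$, and we are in the equality case of Theorem
  \ref{thm:bcg}(ii).

  For the last assertion, Theorem \ref{thm:entropy} gives
  $h(t)^2\le\frac m{2t}$. By Theorem \ref{thm:gromov} and
  \eqref{eq:volupper},
  \[ \|\M\|\le c_n\,h(t)^n\vol_{g(t)}\M
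     \le c_n\Bigl(\frac{m(1+2mt)}{2t}\Bigr)^{\frac n2}\vol_{g(0)}\M , \]
  and we let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:conv}}]
  We use \eqref{eq:norm} with $a=0$, and put $P:=R[\hat g]+nm\ge0$. The
  volume of $\hat g$ decreases by \eqref{eq:nflow}. It is at least
  $\vol_H\M$ by \eqref{eq:vollower} with $f$ the identity, whose derivation
  did not use the initial scalar curvature.

  Suppose that $V_\infty=\vol_H\M$. Choose $c_i\to1$ such that
  $g_i:=c_i\hat g(t_i)$ has volume $\vol_H\M$. Theorem \ref{thm:entropy}
  gives $h[g_i]\le m/\sqrt{c_i}$, and Theorem \ref{thm:bcg}(ii) gives
  $h[g_i]\ge m$. The convergence now follows from Theorem \ref{thm:song}.

  Finally let $n=4$, and suppose that $P$ is bounded for $\tau\ge0$. Since
  $\frac{\mathrm d}{\mathrm d\tau}\vol\M=-\int P\dV$, both $\int P\dV$ and
  $\int P^2\dV$ are integrable over $\tau\in[0,\infty)$. If $E$ denotes the
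  trace-free Ricci tensor, then
  $\partial_\tau P=\Delta P+2|E|^2+\frac12P(P-12)$, and so
  \[ \frac{\mathrm d}{\mathrm d\tau}\int_\M P\dV
     =\int_\M\Bigl(2|E|^2-\frac12P^2-6P\Bigr)\dV . \]
  As $\int P\dV$ is bounded, $\int|E|^2\dV$ is also integrable in $\tau$.
  Hence $\int(P+|E|^2)\dV\to0$ along some sequence $\tau_j\to\infty$. We
  apply the Chern-Gauss-Bonnet formula to both $H$ and $\hat g$, and use
  $R^2\ge144-24P$, to find
  \begin{align*}
    24\vol_H\M=32\pi^2\chi(\M)
    &=\int_\M\Bigl(|\mathrm{Weyl}|^2-2|E|^2+\frac{R^2}6\Bigr)\dV\\
    &\ge24\vol_{\hat g}\M-\int_\M\bigl(4P+2|E|^2\bigr)\dV .
  \end{align*}
  Evaluating along $\tau_j$ shows that $V_\infty\le\vol_H\M$.
\end{proof}

\appendix

\section{A comparison principle}

The following weak maximum principle needs no hypothesis at infinity,
because the subsolution has compact support.

\begin{lemma}\label{lem:comp}
  Let $\bigl(g(\tau)\bigr)_{\tau\in[\tau_0,\tau_1]}$ be a smooth family of
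  metrics on $\M$ with $\partial_\tau\mathrm dV\le K\dV$. Let $W$ be a
  Lipschitz function with compact support in $\M\times[\tau_0,\tau_1]$, and
  let $b\ge0$ be a $C^1$ function of $\tau$. Suppose that for almost every
  $\tau$, and all Lipschitz $\eta\ge0$ with compact support,
  \[ \int_\M\bigl(\eta\,\partial_\tau W+\langle\nabla\eta,\nabla W\rangle\bigr)\dV
     \le b'(\tau)\int_\M\eta\dV . \]
  If $W\le b$ at time $\tau_0$, then $W\le b$ throughout.
\end{lemma}

\begin{proof}
  The function $\eta:=\max\{W-b,0\}$ has compact support because $b\ge0$.
  Using it as the test function gives, for almost every $\tau$,
  \[ \frac{\mathrm d}{\mathrm d\tau}\int_\M\eta^2\dV
     \le-2\int_\M|\nabla\eta|^2\dV+K\int_\M\eta^2\dV . \]
  Since $\eta$ vanishes at time $\tau_0$, it vanishes identically.
\end{proof}

\section{Further supporting results}

The only curvature estimate that we use is the following.

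\begin{thm}{\rm (Chen \cite[Corollary 2.3]{Che09}.)}\label{thm:chen}
  Let $\bigl(g(t)\bigr)_{t\in[0,T]}$ be a complete Ricci flow on $\M^n$ with
  $R[g(0)]\ge-\kappa$, where $\kappa\in(0,\infty]$. Then
  $R[g(t)]\ge-\frac n{2t+n/\kappa}$.
\end{thm}

If the flow is only defined and complete for $t>0$, we apply this on
$[\delta,T]$ and let $\delta\searrow0$ to obtain $R\ge-\frac n{2t}$.

The cut locus is handled by two standard facts. For (i), apply the
semiconcavity of the distance from a closed set \cite{MM03} to the diagonal,
near which $d^2$ is smooth. Part (ii) holds because the distributional
Hessian of a convex function is a nonnegative measure.

\begin{lemma}\label{lem:semi}
  {\rm (i)} On a complete Riemannian manifold $\M$, the function $d^2$ is
  locally semiconcave on $\M\times\M$.

  {\rm (ii)} Let $\psi$ be a locally semiconvex function on a Riemannian
  manifold which is $C^2$ outside a closed null set. Then its pointwise
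  Laplacian is locally integrable, and is no larger than its distributional
  Laplacian.
\end{lemma}

We conclude with the results on volume entropy that we have quoted.

\begin{thm}{\rm (Besson-Courtois-Gallot \cite{BCG95}.)}\label{thm:bcg}
  Let $n\ge3$.
  \begin{enumerate}
  \item[(i)] Every positive definite symmetric $n\times n$ matrix $A$ of
    trace one satisfies
    \[ \frac{(\det A)^{1/2}}{\det(\mathrm{Id}-A)}
       \le\Bigl(\frac{\sqrt n}{n-1}\Bigr)^n . \]
  \item[(ii)] Let $f:(\M^n,g)\to(\N^n,H)$ be a map of nonzero degree between
    closed oriented manifolds, with $H$ hyperbolic. Then
    \[ h[g]^n\vol_g\M\ge(n-1)^n\,|\deg f|\,\vol_H\N . \]
    If equality holds, then a constant multiple of $g$ is hyperbolic, and
    for that metric $f$ is homotopic to a Riemannian covering.
  \end{enumerate}
\end{thm}

\begin{thm}{\rm (Gromov \cite{Gro82}.)}\label{thm:gromov}
  There exists $c_n<\infty$ such that every closed oriented Riemannian
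  manifold $(\M^n,g)$ satisfies $\|\M\|\le c_n\,h[g]^n\vol_g\M$.
\end{thm}

\begin{thm}{\rm (Song \cite{Son23}.)}\label{thm:song}
  Let $(\M^n,H)$ be a closed oriented hyperbolic manifold, $n\ge3$, and let
  $g_i$ be metrics on $\M$ with $\vol_{g_i}\M=\vol_H\M$ and $h[g_i]\to n-1$.
  Then there are smooth subsets $Z_i\subset\M$, whose $g_i$-volume and
  boundary area tend to zero, such that $(\M\setminus Z_i,g_i)$ converges to
  $(\M,H)$ in the measured Gromov-Hausdorff sense.
\end{thm}

\begin{thebibliography}{BCG95}

\bibitem[AST07]{AST07} I.~Agol, P.~A.~Storm and W.~P.~Thurston,
\emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds},
J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem[Bam20]{Bam20} R.~H.~Bamler,
\emph{Entropy and heat kernel bounds on a Ricci flow background},
arXiv:2008.07093.

\bibitem[BCG91]{BCG91} G.~Besson, G.~Courtois and S.~Gallot,
\emph{Volume et entropie minimale des espaces localement sym\'etriques},
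Invent. Math. \textbf{103} (1991).

\bibitem[BCG95]{BCG95} G.~Besson, G.~Courtois and S.~Gallot,
\emph{Entropies et rigidit\'es des espaces localement sym\'etriques de
courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem[Che09]{Che09} B.-L.~Chen,
\emph{Strong uniqueness of the Ricci flow},
J. Differential Geom. \textbf{82} (2009).

\bibitem[FZZ08]{FZZ08} F.~Fang, Y.~Zhang and Z.~Zhang,
\emph{Non-singular solutions to the normalized Ricci flow equation},
Math. Ann. \textbf{340} (2008).

\bibitem[GT11]{GT11} G.~Giesen and P.~M.~Topping,
\emph{Existence of Ricci flows of incomplete surfaces},
Comm. Partial Differential Equations \textbf{36} (2011).

\bibitem[Gro82]{Gro82} M.~Gromov,
\emph{Volume and bounded cohomology},
Publ. Math. IH\'ES \textbf{56} (1982).

\bibitem[Ham82]{Ham82} R.~S.~Hamilton,
\emph{Three-manifolds with positive Ricci curvature},
J. Differential Geom. \textbf{17} (1982).

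\bibitem[HP26]{HP26} S.~Huang and Z.~Peng,
\emph{Pseudolocality and strong uniqueness for complete Ricci flows},
arXiv:2610.18364.

\bibitem[KSX23]{KSX23} D.~Kazaras, A.~Song and K.~Xu,
\emph{Scalar curvature and volume entropy of hyperbolic 3-manifolds},
preprint (2023).

\bibitem[Man04]{Man04} A.~Manning,
\emph{The volume entropy of a surface decreases along the Ricci flow},
Ergodic Theory Dynam. Systems \textbf{24} (2004).

\bibitem[MM03]{MM03} C.~Mantegazza and A.~C.~Mennucci,
\emph{Hamilton-Jacobi equations and distance functions on Riemannian
manifolds}, Appl. Math. Optim. \textbf{47} (2003).

\bibitem[Max14]{Max14} D.~M\'aximo,
\emph{On the blow-up of four-dimensional Ricci flow singularities},
J. Reine Angew. Math. \textbf{692} (2014).

\bibitem[MW14]{MW14} O.~Munteanu and J.~Wang,
\emph{Geometry of manifolds with densities},
Adv. Math. \textbf{259} (2014).

\bibitem[Per02]{Per02} G.~Perelman,
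\emph{The entropy formula for the Ricci flow and its geometric applications},
arXiv:math/0211159.

\bibitem[Sch89]{Sch89} R.~Schoen,
\emph{Variational theory for the total scalar curvature functional for
Riemannian metrics and related topics},
Lecture Notes in Math. \textbf{1365}, Springer (1989).

\bibitem[Son23]{Son23} A.~Song,
\emph{Entropy and stability of hyperbolic manifolds},
arXiv:2302.07422.

\bibitem[Top15]{Top15} P.~M.~Topping,
\emph{Uniqueness of instantaneously complete Ricci flows},
Geom. Topol. \textbf{19} (2015).

\bibitem[Zha12]{Zha12} Q.~S.~Zhang,
\emph{Bounds on volume growth of geodesic balls under Ricci flow},
Math. Res. Lett. \textbf{19} (2012).

\end{thebibliography}

\end{document}
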